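# Minimal hypersurfaces of least area in every dimension, and regularity of least-mass stationary varifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mazet and Rosenberg proved that a closed oriented Riemannian $(n+1)$-manifold, $2\le n\le 6$, contains a minimal hypersurface of least area among smooth embedded ones, and that it has index at most one. We remove the upper bound on $n$, with no curvature assumption. We also enlarge the class of competitors to all stationary varifolds satisfying a parity condition, which cannot be dropped. Every minimizer in this class is an embedded hypersurface of index at most one, smooth outside a set of dimension $n-7$. As consequences, we answer the question of Mazet and Rosenberg on minimizing sequences, and we obtain smooth closed minimal hypersurfaces for generic metrics of positive Ricci curvature on oriented manifolds of dimension at most 11.

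## 1. Introduction

### Notation

Throughout, $(M^{n+1},g)$ is smooth, closed and connected, and $n\ge2$. We fix a coefficient group $G=\mathbb Z_2$ or $G=\mathbb Z$. **When $G=\mathbb Z$ we assume that $M$ is oriented.**

A *minimal hypersurface* is a connected smooth embedded hypersurface $\Sigma$ of finite area $|\Sigma|$ such that:

- its varifold $\mathbf v(\Sigma)$ is stationary in $M$;
- $\operatorname{sing}\Sigma=\overline\Sigma\setminus\Sigma$ is empty if $n\le 6$, and has Hausdorff dimension at most $n-7$ otherwise.

Index and stability refer to variations compactly supported in $\Sigma$. Put

$$\mathcal A_{\mathbb Z_2}=\inf_\Sigma|\Sigma|,\qquad \mathcal A_{\mathbb Z}=\inf\big(\{|\Sigma|:\Sigma\text{ two-sided}\}\cup\{2|\Sigma|:\Sigma\text{ one-sided}\}\big).$$

For $n\le6$, $\mathcal A_{\mathbb Z}$ is the invariant $\mathcal A_1(M)$ of [MR].

We write $P(E)$ for the perimeter of $E\subset M$ and $\mathbf M$ for mass. A *path* is a one-parameter family of sets of finite perimeter that is continuous for the distance $\operatorname{vol}(E\triangle F)$. The *width* is

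$$W=\inf\big\{\sup_tP(E_t):\ (E_t)_{t\in[0,1]}\text{ is a path from }\emptyset\text{ to }M\big\}.$$

### Previous results

- **Mazet–Rosenberg** [MR, Theorem A]. For $n\le6$, $\mathcal A_{\mathbb Z}$ is attained. A minimizer is a two-sided min-max hypersurface of index one, or is two-sided and stable, or is one-sided and stable with a double cover of index 0 or 1. They ask whether minimal hypersurfaces with areas tending to $\mathcal A_{\mathbb Z}$ converge to one of these.
- **Song** [So]. For $n\le6$, the least area among closed smooth *immersed* minimal hypersurfaces is attained, and every minimizer is embedded.
- **Zhou** [Z1, Z2]. If $\operatorname{Ric}>0$, the min-max hypersurface realizes $\mathcal A_{\mathbb Z}$ in every dimension. Under this assumption the one-sided alternative was excluded by Ketover–Marques–Neves [KMN] for $n\le6$, and by Ramírez-Luna [RL] and Bellettini [B] in general.
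- **Chodosh–Liokumovich–Spolaor** [CLS] proved one-sided local minimizing properties of min-max hypersurfaces. **Bellettini–Marshall-Stevens** [BM] proved minimization on both sides near *isolated* singularities when $\operatorname{Ric}>0$.
- In dimension 8, smooth minimal hypersurfaces exist for generic metrics, by [CLS] when $\operatorname{Ric}>0$ and by Li–Wang [LW] in general.

### New results

**Definition.** An integral $n$-varifold is *$G$-cyclic* if it equals $\mathbf v(T)+2V'$, where $T$ is a rectifiable $n$-cycle with coefficients in $G$ and $V'$ is an integral varifold.

A nonzero stationary rectifiable $n$-varifold $V$ is *$G$-admissible* if there is such a cycle $T$, possibly zero, for which:

- $\|T\|\le\|V\|$;
- $V$ has density at least 2 at $\|V\|$-almost every point where $T$ has density zero.

Nonzero stationary $G$-cyclic varifolds are $G$-admissible. Closed immersed or branched minimal hypersurfaces, and their varifold limits, are $\mathbb Z_2$-cyclic. The oriented ones and their limits are $\mathbb Z$-cyclic. An admissible varifold need not have integer density, and nothing is assumed about its singular set or its index.

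**Theorem 1.** *Let $n\ge2$ be arbitrary.*

**(a)** *Every $G$-admissible varifold $V$ satisfies $\mathbf M(V)\ge\mathcal A_G$, and equality is attained.*

**(b)** *If equality holds, there is a minimal hypersurface $\Sigma$ for which one of the following is true.*

- **(I)** *$V=\mathbf v(\Sigma)$, $\Sigma$ bounds an open set $U$, has index one, and $|\Sigma|=W$. There is a path $(E_t)$ from $\emptyset$ to $M$ with $E_{1/2}=U$ and $\sup_{|t-1/2|\ge\varepsilon}P(E_t)<W$ for every $\varepsilon>0$.*
- **(II)** *$V=\mathbf v(\Sigma)$ and $\Sigma$ is stable. It is two-sided if $G=\mathbb Z$.*
- **(III)** *$G=\mathbb Z$, $V=2\mathbf v(\Sigma)$, $\Sigma$ is one-sided, and its two-sided double cover is stable.*

**(c)** *In case (I), the whole singular set has an open neighbourhood $N$ such that $P(U)\le P(F)$ whenever $F\triangle U\Subset N$. In particular, all tangent cones of $\Sigma$ are area-minimizing.*

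The first corollary answers the question of Mazet and Rosenberg.

**Corollary 2.** *Let $V_i$ be nonzero stationary $G$-cyclic varifolds with $\mathbf M(V_i)\to\mathcal A_G$. A subsequence converges to a varifold of type (I), (II) or (III), with Hausdorff convergence of supports. For types (I) and (II), the convergence is smooth and of multiplicity one away from $\operatorname{sing}\Sigma$.*

*If $n\le6$, there is $\delta>0$ such that every nonzero stationary $\mathbb Z_2$-cyclic varifold of mass less than $\mathcal A_{\mathbb Z_2}+\delta$ is a smooth connected embedded hypersurface with multiplicity one.*

**Corollary 3.** *If $M$ is oriented, every nonzero stationary rectifiable $n$-varifold $V$ with density at least one has $\mathbf M(V)\ge\frac12\mathcal A_{\mathbb Z}$. Equality forces $V=\mathbf v(\Sigma)$ with $\Sigma$ as in (III).*

**Theorem 4.** *Let $M$ be oriented, let $n+1\le 11$, and let $\Sigma$ be a minimizer of type (I). There are metrics $g_i\to g$ in $C^\infty$ and smooth closed embedded $g_i$-minimal hypersurfaces converging to $\Sigma$ as varifolds.*

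*Consequently, an open and dense set of the metrics of positive Ricci curvature on $M$ admit a smooth closed embedded minimal hypersurface.*

To my knowledge, the following points are new.

1. For $n\ge7$ and arbitrary metrics: the existence and classification of least-area minimal hypersurfaces.
2. In every dimension, including $n=2$: the bound for singular competitors, the regularity of all minimizers, and Corollaries 2 and 3.
3. Part (c) at non-isolated singularities, and Theorem 4 in dimensions 9, 10 and 11.

Case (III) also eliminates the index-one double cover allowed in [MR]. For $n\le6$ that particular point can be obtained from the catenoid estimate of [KMN].

I do not claim smooth convergence to limits of type (III) in Corollary 2, nor that the smooth hypersurfaces in Theorem 4 have least area.

**The parity condition is necessary.** Let $\mathbb Z_3$ act on the unit sphere $S^3\subset\mathbb C^2$ by scalars, and let $M=S^3/\mathbb Z_3$. The set $\{z_1^3\in[0,\infty)\}$ consists of three hemispheres meeting at $120^\circ$. It descends to a singular stationary integral varifold of mass $2\pi$.

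An embedded minimal surface in $M$ lifts to one in $S^3$. The lift is connected by Frankel's theorem and has Euler characteristic divisible by 3. It therefore has positive genus, and area at least $2\pi^2$ by [MN]. Hence $\mathcal A_G\ge2\pi^2/3>2\pi$.

### Method and credit

The main new tool is Proposition 9. It contracts sets in the complement of a stationary varifold of unknown regularity, with no min-max argument in the complement. It lets us verify the hypotheses of Wickramasekera's regularity theorem for a minimizer.

Several ideas come from earlier work.

- Placing a minimal hypersurface in an optimal sweepout is the strategy of Calabi–Cao [CC], Marques–Neves, and [Z1, MR, So].
- Two-colouring the complement and rounding corners appear in [CC, So].
- Alternating deformations in disjoint regions goes back to Pitts [P]. Our version is close to [CLS].
- Keeping a hole open in a double sheet is the idea of [KMN, B].
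- Distance functions to singular minimal hypersurfaces are used in [Z2], following Gromov.
- Lemma 5 is a quantitative form of interpolation lemmas in [P, Z2, CL]. Lemma 8 is a variant of the outer Minkowski content formula [V].

## 2. Results used

We use the standard theory of varifolds, currents and sets of finite perimeter [F, Si], including monotonicity, slicing and Allard's regularity theorem.

We also use the usual cutoff argument around small singular sets. Suppose $V$ is stationary and integral, and $\mathcal H^{n-1}(\operatorname{sing}V)=0$. Then each component of $\operatorname{reg}V$ has constant multiplicity, is itself stationary, and is a cycle mod 2. It is an integral cycle if it is two-sided and $M$ is oriented.

**(F1) Compactness** (Allard [Si, §42]; White [W1, Theorems 1.1, 1.2]). Let $V_i\neq0$ be $G$-cyclic, with bounded mass and generalized mean curvature tending uniformly to zero. A subsequence converges to a stationary $G$-cyclic varifold. By monotonicity, the limit is nonzero and the supports converge in the Hausdorff sense.

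**(F2) Minimization** [F, Si]. Every nonzero class in $H_n(M;G)$ contains a cycle of least mass. Any such cycle is stationary, stable, and smooth outside a set of dimension at most $n-7$, which is empty if $n\le6$.

**(F3) Min-max.** There is a minimal hypersurface $\Sigma$ with $|\Sigma|\le W$. If $M$ is oriented, it can be chosen so that either it is two-sided or $2|\Sigma|\le W$. Thus $\mathcal A_G\le W$.

This is the theorem of Almgren, Pitts and Schoen–Simon [P, SS]. For the passage from our paths to min-max sweepouts see [Z2] and [CL, Theorem 1.4]. For the multiplicity of one-sided components see [Z1, Proposition 6.1] when $n\le6$, and [CLS, Theorem 0.4] when $n\ge7$.

**(F4) Maximum principle** [W2]. Let $K$ be the support of a stationary $n$-varifold. Suppose $f$ is smooth, $f|_K$ has a local maximum at $x$, and $\nabla f(x)\ne0$. Then the trace of $D^2f(x)$ on $\nabla f(x)^\perp$ is at most zero.

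**(F5) Regularity** (Wickramasekera [Wi]). A point $p$ is a *classical singularity* if, near $p$, the support is a union of at least three embedded $C^{1,\beta}$ hypersurfaces-with-boundary meeting only along a common boundary through $p$. Suppose a stationary integral $n$-varifold in an open subset of $M$ has stable regular part and no classical singularities. Then its singular set is empty if $n\le6$, and has dimension at most $n-7$ otherwise.

**(F6) Boundary point lemma** (Finn–Gilbarg [FG]; see also [R]). Let $w$ be positive in a $C^{1,\beta}$ domain and $C^1$ up to the boundary. Suppose it solves a uniformly elliptic equation
$$\partial_i(a^{ij}\partial_jw+b^iw)+c^i\partial_iw+ew=0$$
with Hölder coefficients. Then $\nabla w\ne0$ at every boundary point where $w=0$.

Let $\alpha$ be the infimum of the masses of nonzero stationary $G$-cyclic varifolds. By (F1) and (F3),

$$\alpha\text{ is attained},\qquad 0<\alpha\le\mathcal A_G\le W.\tag{1}$$

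## 3. Contracting sets in the complement of a stationary varifold

Write $E\sim_aF$ if there is a path from $E$ to $F$ with $\sup_tP(E_t)<a$. This relation is symmetric and transitive, and it is preserved by taking complements.

**Lemma 5 (interpolation).** *There is $C_0=C_0(M,g)$ such that any two sets $E,F$ of finite perimeter are joined by a path with*
$$P(E_t)\le\max\{P(E),P(F)\}+C_0\operatorname{vol}(E\triangle F)^{n/(n+1)}.$$

*Proof.* Let $D=E\triangle F$, and assume $v=\operatorname{vol}D>0$. Choose $k=k(M,g)$ such that, for all $r$, every ball of radius $2r$ is covered by $k$ balls of radius $r$.

The function $r\mapsto\max_p\operatorname{vol}(D\cap B_r(p))$ increases continuously from $0$ to $v$. Choose $r$ where it equals $v/(2k)$, and let $p$ attain the maximum. Then $r\ge cv^{1/(n+1)}$, and
$$\frac v{2k}\le\operatorname{vol}(D\cap B_s(p))\le\frac v2\qquad(r<s<2r).$$

With $B=B_s(p)$, put
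$$E'=(F\cap B)\cup(E\setminus B),\qquad E''=(E\cap B)\cup(F\setminus B).$$
By slicing and the coarea formula, some $s\in(r,2r)$ satisfies
$$P(E')+P(E'')\le P(E)+P(F)+2v/r.$$
So one of $E',E''$ has perimeter at most $\max\{P(E),P(F)\}+Cv^{n/(n+1)}$. Call it $E_{1/2}$. It lies between $E\cap F$ and $E\cup F$. Its distance to each of $E_0=E$ and $E_1=F$ is at most $qv$, where $q=1-1/(2k)$.

Repeat this construction on every dyadic interval. After $\ell$ steps, adjacent sets are at distance at most $q^\ell v$. Every set inserted later between them lies between their intersection and their union. Hence $t\mapsto E_t$ is uniformly continuous on the dyadic rationals.

The total increase of perimeter is at most $C\sum_{\ell\ge0}(q^\ell v)^{n/(n+1)}$. Extend to $[0,1]$ by continuity, and use the lower semicontinuity of $P$. ∎

For the rest of this section, $V$ is a nonzero stationary rectifiable $n$-varifold with density at least one almost everywhere. Put $K=\operatorname{spt}\|V\|$ and $d=\operatorname{dist}(\cdot,K)$.

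By monotonicity, $K$ is rectifiable and $\|V\|=\theta\,\mathcal H^n\llcorner K$ with $1\le\theta\le C$. Moreover, for small $r$,
$$cr^n\le\mathcal H^n(K\cap B_r(x))\le Cr^n\qquad(x\in K).\tag{2}$$
Fix $\kappa>0$ with $\operatorname{Ric}\ge-\kappa$, and let $s_0$ be half the injectivity radius.

**Lemma 6 (truncation).** *If $F$ has finite perimeter and positive distance from $K$, and $0<s<s_0$, then*
$$P(F\cap\{d>s\})\le P(F)+\kappa s\operatorname{vol}(F\cap\{d\le s\}).$$

*Proof.* We first show that, in the sense of distributions,
$$\Delta d\le\kappa d\quad\text{on }\{0<d<s_0\}.\tag{3}$$
On this set $d$ is locally semiconcave. It therefore has a second-order expansion almost everywhere, and the singular part of $\Delta d$ is nonpositive. So it suffices to prove $\Delta\varphi(y)\le\kappa d(y)$ whenever a smooth function $\varphi$ touches $d$ from below at $y$.

Let $r=d(y)$. Let $\gamma:[0,r]\to M$ be a unit-speed geodesic from a nearest point $x\in K$ to $y$. Since $\varphi\le\operatorname{dist}(x,\cdot)$ with equality at $y$,
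$$\nabla\varphi(y)=\gamma'(r),\qquad D^2\varphi(\gamma'(r),\gamma'(r))\le0.$$
Let $\Pi$ be parallel transport along $\gamma$. Near $x$, define
$$\tau=\exp_y\circ\,\Pi\circ\exp_x^{-1},\qquad f(z)=\varphi(\tau z)-\operatorname{dist}(z,\tau z).$$
Then $f$ is smooth, $f\le0$ on $K$, and $f(x)=0$. The first variation of length gives $\nabla f(x)=\gamma'(0)$.

Let $e_1,\dots,e_n$ be a parallel orthonormal frame normal to $\gamma$. The curve $u\mapsto\exp_{\gamma(u)}(te_i)$ joins $\exp_x(te_i)$ to its image under $\tau$. Its length is
$$r-\frac{t^2}2\int_0^r\sec(e_i,\gamma')+o(t^2).$$
Together with (F4), this gives
$$0\ge\sum_iD^2f(e_i,e_i)\ge\sum_iD^2\varphi(e_i,e_i)+\int_0^r\operatorname{Ric}(\gamma',\gamma')\ge\Delta\varphi(y)-\kappa r.$$
This proves (3).

For small $h>0$ put $\chi=\min\{1,(s+h-d)^+/h\}$. Given $0\le u\in C_c^\infty(M\setminus K)$, test (3) with $u\chi$. Since $|\nabla d|=1$ and $-\nabla d\cdot\nabla\chi=|\nabla\chi|$ almost everywhere,
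$$\int u|\nabla\chi|\le\int\chi|\nabla u|+\kappa(s+h)\int u\chi.$$
Consequently
$$\int|\nabla((1-\chi)u)|\le\int|\nabla u|+\kappa(s+h)\int u\chi.$$
Let $u\to1_F$ in $L^1$ with $\int|\nabla u|\to P(F)$, and then let $h\to0$. Lower semicontinuity gives the lemma. ∎

**Lemma 7 (descent).** *If $F$ has positive distance from $K$ and $P(F)<a\le\alpha$, then $F\sim_a\emptyset$.*

*Proof.* Put $b=P(F)$, and choose $\eta>0$ with $b+C_0\eta^{n/(n+1)}<a$. For small $s$, the set $F$ belongs to the compact metric space
$$X_s=\{E\subset\{d>s\}:P(E)\le b\}.$$
Let $Y_s$ consist of the sets joined to $F$ by a finite chain in $X_s$ with consecutive distances less than $\eta$. This subset is closed, so $P$ has a minimizer $E_s$ on $Y_s$. Lemma 5 gives $F\sim_aE_s$. We are done if $E_s=\emptyset$ for some $s$.

Suppose otherwise. Since $E_s$ misses a neighbourhood of $K$ and $M$ is connected, $P(E_s)>0$.

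Let $E$ be any set of finite perimeter at positive distance from $K$, with $\operatorname{vol}(E\triangle E_s)<\eta$. Put $E'=E\cap\{d>s\}$. Either $P(E')>b$ or $E'\in Y_s$, and in both cases $P(E_s)\le P(E')$. By Lemma 6,
$$P(E_s)\le P(E)+\kappa s\operatorname{vol}(E\triangle E_s).$$
Apply this to the images of $E_s$ under the flow of a vector field $X$, for small times of both signs. We obtain
$$|\delta\mathbf v(\partial^*E_s)(X)|\le\kappa s\int_{\partial^*E_s}|X|\,d\mathcal H^n.$$
The varifolds $\mathbf v(\partial^*E_s)$ are nonzero and $G$-cyclic. Letting $s\to0$, (F1) produces a nonzero stationary $G$-cyclic varifold of mass at most $b<\alpha$. This contradicts the definition of $\alpha$. ∎

We now treat sets that touch $K$. For $F$ of finite perimeter, let $j_F(x)$ be twice the Lebesgue density of $F$ at $x$, and let $F^{(1)}$ be the set of points of density one.

By the De Giorgi–Federer structure theorem, at $\mathcal H^n$-almost every $x\in K$ we have $j_F(x)\in\{0,1,2\}$. At such a point, the blow-up of $F$ consists of $j_F(x)$ of the two half-spaces bounded by $T_xK$. Define
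$$\widehat P(F)=P(F;M\setminus K)+\int_Kj_F\,d\mathcal H^n=P(F)+2\mathcal H^n(K\cap F^{(1)}).\tag{4}$$
This is the perimeter of $F$ after cutting $M$ open along $K$.

**Lemma 8.** *There are $s_i\downarrow0$ with $\limsup_i P(F\cap\{d>s_i\})\le\widehat P(F)$.*

*Proof.* Let $\sigma=\mathcal H^n\llcorner K$. By Fubini's theorem,
$$\frac{\operatorname{vol}(F\cap\{d<r\})}r=\int I_r\,d\sigma,\qquad I_r(x)=\frac1r\int_{F\cap\{d<r\}\cap B_{2r}(x)}\frac{dy}{\sigma(B_{2r}(y))}.$$
If $d(y)<r$, then $\sigma(B_{2r}(y))\ge cr^n$ by (2). So the functions $I_r$ are uniformly bounded.

At almost every $x$, the blow-ups of $\sigma$ converge to $\mathcal H^n\llcorner T_xK$. By (2), the blow-ups of $K$ then converge to $T_xK$ locally in the Hausdorff sense. Let $z$ be the height over this plane, and $\omega_n$ the volume of the unit $n$-ball. Then
$$\lim_{r\to0}I_r(x)=j_F(x)\int_{B_2\cap\{0<z<1\}}\frac{dy}{\omega_n(4-z^2)^{n/2}}=j_F(x).$$
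Dominated convergence gives $r^{-1}\operatorname{vol}(F\cap\{d<r\})\to\int j_F\,d\sigma$.

For almost every $s$, slicing gives
$$P(F\cap\{d>s\})\le P(F;M\setminus K)+\mathcal H^n(F\cap\{d=s\}).$$
Average over $s\in(0,r)$, use the coarea formula, and let $r\to0$. ∎

**Proposition 9.** *If $\widehat P(F)<a\le\alpha$, then $F\sim_a\emptyset$.*

*Proof.* The sets $F_i=F\cap\{d>s_i\}$ of Lemma 8 converge to $F$, because $\operatorname{vol}K=0$. Also $P(F)\le\widehat P(F)$. For large $i$, Lemma 5 gives $F\sim_aF_i$, and Lemma 7 gives $F_i\sim_a\emptyset$. ∎

## 4. Proof of Theorem 1

Let $V$ be $G$-admissible, with associated cycle $T$, and assume
$$m:=\mathbf M(V)\le\alpha.$$
We show that $V$ is of type (I), (II) or (III), and that (c) holds.

This suffices. Every varifold of these types has mass at least $\mathcal A_G$. Applying the conclusion to a varifold attaining $\alpha$, and using (1), gives $\alpha=\mathcal A_G$. All parts of the theorem then follow.

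### Step 1. The cycle $T$ is not a boundary

Let $T'$ minimize mass in the homology class of $T$. Then
$$\alpha\le\mathbf M(T')\le\mathbf M(T)\le m\le\alpha.$$
So $V=\mathbf v(T)$ and $T$ is minimizing. By (F2), each component of its regular part, taken with multiplicity one, is a stable minimal hypersurface and a $G$-cycle. Each therefore has area at least $\alpha$. Hence there is only one component, and its multiplicity is one. This is type (II).

From now on, $T$ is a boundary.

### Step 2. Colouring the complement

Modulo 2, the cycle $T$ bounds a set $U_+$ of finite perimeter, with $\partial^*U_+\subset K=\operatorname{spt}\|V\|$. We may take $U_+$ to be a union of components of $M\setminus K$. Let $U_-$ be the union of the remaining components. One of these two sets may be empty.

Up to an $\mathcal H^n$-null set, $K$ is the disjoint union of
$$K_0=\partial^*U_+,\qquad K_+=K\cap U_+^{(1)},\qquad K_-=K\cap U_-^{(1)}.$$
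On $K_\pm$ the multiplicity of $T$ is even, so admissibility gives $\theta\ge2$ almost everywhere there. Therefore
$$m\ge\mathcal H^n(K_0)+2\mathcal H^n(K_+)+2\mathcal H^n(K_-),\qquad\widehat P(U_\pm)=\mathcal H^n(K_0)+2\mathcal H^n(K_\pm).\tag{5}$$

Write $\sim$ for $\sim_m$. Since $m\le W$,
$$\emptyset\not\sim M.\tag{6}$$
If $U_-\sim\emptyset$, then $U_+\sim M$. So $U_+\sim\emptyset$ and $U_-\sim\emptyset$ cannot both hold. After exchanging signs we may assume
$$U_+\not\sim\emptyset.\tag{7}$$
Proposition 9 then gives $\widehat P(U_+)\ge m$. By (5), we conclude that $\widehat P(U_+)=m$, that $\mathcal H^n(K_-)=0$, and that
$$V=\mathbf v(K_0)+2\mathbf v(K_+).$$
In particular $V$ is integral. There are two cases.

- **Case A:** $\mathcal H^n(K_+)=0$. Then $P(U_\pm)=m$, and $\widehat P=P$ on subsets of $U_+$ and on subsets of $U_-$.
- **Case B:** $\mathcal H^n(K_+)>0$.

In Steps 3 and 4, $U$ denotes either of $U_\pm$ in Case A, and denotes $U_+$ in Case B. Thus $\widehat P(U)=m$, and every smooth piece of $K$ has $U$ on at least one side.

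### Step 3. Dents

Let $O$ be open. A *dent of $U$ in $O$* is a path $(D_t)_{t\in[0,1]}$ of subsets of $U$ such that:

- $D_0=\emptyset$, and all $D_t$ lie in a fixed compact subset of $O$;
- $t\mapsto\widehat P(U\setminus D_t)$ is continuous, and is less than $m$ for $t>0$.

By Proposition 9, $U\setminus D_1\sim\emptyset$.

**Lemma 10.** *In Case A, $U_+$ and $U_-$ cannot have dents in disjoint open sets. In Case B, $U_+$ has no dent in $O$ if $\mathcal H^n(K_+\setminus O)>0$.*

*Proof.* In Case A, suppose $D^\pm_t$ are such dents, and put
$$F(s,t)=(U_+\setminus D_s^+)\cup D_t^-.$$
By locality of the perimeter,
$$P(F(s,t))=P(U_+\setminus D^+_s)+P(U_-\setminus D^-_t)-m.$$
This is bounded by a constant less than $m$ on the two edges $s=1$ and $t=1$. Hence
$$\emptyset\sim F(1,0)\sim F(1,1)\sim F(0,1)\sim M,$$
contradicting (6).

In Case B, formula (4) gives
$$P(U_+\setminus D_t)\le m-2\mathcal H^n(K_+\setminus O)$$
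for all $t$. Hence $U_+\sim U_+\setminus D_1\sim\emptyset$, contradicting (7). ∎

### Step 4. Two sources of dents

A *test function* is a compactly supported Lipschitz function $\phi$ on $\operatorname{reg}V$. Put
$$Q(\phi)=\int_{\operatorname{reg}V}|\nabla\phi|^2-\big(|A|^2+\operatorname{Ric}(\nu,\nu)\big)\phi^2\,d\mathcal H^n.$$
This is defined whether or not $\operatorname{reg}V$ is two-sided. On each component, the second variation of area along a normal field $\xi$ is $Q(|\xi|)$. So $Q\ge0$ implies stability.

**Lemma 11.** *The set $U$ has a dent in $O$ in each of the following situations.*

1. *Some test function supported in $O$ has $Q(\phi)<0$.*
2. *$O$ contains a classical singularity of $V$.*

*Proof.* (1) We may assume that $\phi\ge0$ and that it is supported in one component $R$ of $\operatorname{reg}V$. The unit normals $(x,\nu)$ of $R$ that point into $U$ form a covering $\widetilde R\to R$ of degree $q\in\{1,2\}$. For small $t$, put
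$$D_t=\{\exp_x(z\nu):(x,\nu)\in\widetilde R,\ 0<z<t\phi(x)\}.$$
In (4), removing $D_t$ replaces $q$ copies of $\{\phi>0\}$ by the normal graph of $t\phi$ over the corresponding part of $\widetilde R$. Thus
$$\widehat P(U\setminus D_t)=m+\tfrac q2t^2Q(\phi)+o(t^2).$$
Restricting to a short time interval and rescaling $t$ gives a dent.

(2) Let $\ell\ge3$ sheets meet along their common boundary $L$, with $p\in L\cap O$. The interiors of the sheets are smooth and minimal, by the constancy theorem and elliptic regularity.

No two sheets have the same inward conormal at $p$. Otherwise they would be ordered graphs over a common $C^{1,\beta}$ domain, with the same value and gradient at the boundary point $p$. Their difference would contradict (F6).

The sheets therefore cut a neighbourhood of $p$ into $\ell$ sectors, whose angles at $p$ are positive and sum to $2\pi$. Every sheet borders a sector contained in $U$, and one sector borders only two sheets. So at least two sectors lie in $U$. Since $\ell\ge3$, one of them, say $S$, has angle in $(0,\pi)$.

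Let $\Gamma$ be the union of the two faces of $S$, and let $\tau_1,\tau_2$ be their inward conormals along $L$. In local coordinates, let $e$ be the constant vector field equal to $\tau_1+\tau_2$ at $p$. Near $p$, it points strictly into $S$ along both faces, and $\langle e,\tau_1+\tau_2\rangle>0$ on $L$.

Take a smooth cutoff $\zeta\ge0$ supported close to $p$, with $\zeta(p)>0$. The flow $\Phi_t$ of $\zeta e$ maps $S$ into itself. For $t>0$ it moves $\Gamma\cap\{\zeta>0\}$ into the open sector. Put $D_t=S\setminus\Phi_t(S)$. Since the faces are minimal, the first variation formula gives
$$\widehat P(U\setminus D_t)-m=\mathcal H^n(\Phi_t\Gamma)-\mathcal H^n(\Gamma)=-t\int_L\zeta\langle e,\tau_1+\tau_2\rangle\,d\mathcal H^{n-1}+o(t).$$
This again gives a dent. ∎

### Step 5. Regularity

Points have zero capacity in dimension $n\ge2$. A logarithmic cutoff therefore gives:

> $(*)$ If $Q(\phi)<0$ and $p\in M$, there is a test function with $Q<0$ that is supported in $\operatorname{spt}\phi$ and vanishes near $p$.

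If $p$ is not a regular point, there is nothing to prove, since $p\notin\operatorname{spt}\phi$.

*Case A.* The edge of a classical singularity has dimension $n-1\ge1$, so it contains two distinct classical singularities. Lemma 11 would give dents of $U_+$ and $U_-$ in disjoint balls, contradicting Lemma 10. So there are no classical singularities.

Next, suppose that every ball about some point $p$ supports a test function with $Q<0$. By $(*)$, there are two such functions with disjoint supports. Lemmas 10 and 11 again give a contradiction. Thus $\operatorname{reg}V$ is stable in a small ball about every point.

*Case B.* A sufficiently small ball $O$ satisfies $\mathcal H^n(K_+\setminus O)>0$. So Lemmas 10 and 11 exclude classical singularities.

Choose $p$ in the support of $\mathcal H^n\llcorner K_+$. If some test function had $Q<0$, then $(*)$ and Lemma 11 would give a dent in $M\setminus\overline{B_r(p)}$ for some $r>0$. This contradicts Lemma 10. Hence
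$$Q(\phi)\ge0\quad\text{for all test functions, in Case B.}\tag{8}$$

In both cases (F5) applies near every point. So $\operatorname{sing}V$ is empty if $n\le6$, and has dimension at most $n-7$ otherwise.

Let $\Sigma$ be a component of $\operatorname{reg}V$, with multiplicity $k\in\{1,2\}$. If $k=1$, then $\Sigma$ has $U_+$ on exactly one side, so it is two-sided. In either case $k\mathbf v(\Sigma)$ is stationary and $G$-cyclic, and so $k|\Sigma|\ge\alpha\ge m$. It follows that
$$V=k\,\mathbf v(\Sigma),\qquad m=\alpha.$$

### Step 6. Classification

*Suppose $k=2$.* We are in Case B. Since $|\Sigma|<\alpha$, the varifold $\mathbf v(\Sigma)$ is not $G$-cyclic. So $G=\mathbb Z$ and $\Sigma$ is one-sided.

Let $u$ be a test function on the two-sided double cover, and let $\iota$ be the deck involution. The function $\phi=(u^2+(u\circ\iota)^2)^{1/2}$ descends to $\Sigma$, and
$$|\nabla\phi|^2\le|\nabla u|^2+|\nabla(u\circ\iota)|^2.$$
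So the second variation along $u$ is at least $Q(\phi)$, which is nonnegative by (8). This is type (III).

*Suppose $k=1$.* We are in Case A, and $\Sigma$ bounds $U_+$. If $\Sigma$ is stable, it is of type (II). Assume it is unstable.

If its index were at least two, some connected smooth domain $\Omega\Subset\Sigma$ would have a negative second Dirichlet eigenvalue. (Take $\Omega=\Sigma$ if $\Sigma$ is compact.) A second eigenfunction $u$ changes sign, and its positive and negative parts both have $Q<0$. For small $\varepsilon>0$, the test functions $(u-\varepsilon)^+$ and $(-u-\varepsilon)^+$ have $Q<0$ and disjoint compact supports. This contradicts Lemmas 10 and 11. So the index is one.

By Lemma 11, there are dents $D^\pm_t$ of $U_\pm$ in a common open set $O\Subset M\setminus\operatorname{sing}\Sigma$. Concatenate the following four paths:

1. a path realizing $\emptyset\sim U_+\setminus D_1^+$;
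2. the path $U_+\setminus D^+_{1-t}$;
3. the path $U_+\cup D^-_t$;
4. a path realizing $U_+\cup D_1^-\sim M$.

The perimeter equals $m$ at the midpoint. Outside any neighbourhood of the midpoint, its supremum is less than $m$. Hence $W\le m$, and (1) gives $W=m$. This is type (I), with $U=U_+$.

### Step 7. Proof of (c)

Keep the dents $D^\pm_t$ from Step 6, and choose $\gamma>0$ with $P(U_\pm\setminus D_1^\pm)\le m-\gamma$. Let $N$ be an open neighbourhood of $\operatorname{sing}\Sigma$, disjoint from $O$, with
$$C_0\operatorname{vol}(N)^{n/(n+1)}<\gamma.$$

Suppose $F\triangle U_+\Subset N$ and $P(F)<m$. Since
$$P(F\cap U_+)+P(F\cup U_+)\le P(F)+m,$$
one of the two sets on the left has perimeter less than $m$. The argument below is symmetric in the two signs. So, taking complements if necessary, we may assume $F\subset U_+$. Then
$$\emptyset\sim F\sim F\cup D_1^-\sim U_+\cup D_1^-\sim M.$$

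- The first and last relations follow from Proposition 9.
- The second uses the path $F\cup D_t^-$, whose perimeter is at most $P(F)$.
- The third follows from Lemma 5, because both sets have perimeter at most $m-\gamma$ and they differ only in $N$.

This contradicts (6), and Theorem 1 is proved. ∎

## 5. Proofs of the corollaries

*Corollary 2.* By (F1), a subsequence converges, together with its supports, to a stationary $G$-cyclic varifold of mass $\mathcal A_G$. Theorem 1 identifies the limit. For types (I) and (II) the limit has multiplicity one, so Allard's theorem gives smooth graphical convergence away from $\operatorname{sing}\Sigma$.

If the last assertion failed, there would be a sequence of counterexamples with masses tending to $\mathcal A_{\mathbb Z_2}$. Type (III) does not occur for $G=\mathbb Z_2$, and the singular set is empty for $n\le 6$. So a subsequence would eventually consist of smooth multiplicity-one graphs over $\Sigma$, a contradiction. ∎

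*Corollary 3.* The varifold $2V$ is $\mathbb Z$-admissible with $T=0$, so Theorem 1(a) gives the inequality. In the equality case, $2V$ is a minimizer with density at least two, so it is of type (III). ∎

## 6. Proof of Theorem 4

We use one further result, which was not needed above. It is due to Smale in dimension 8, to Chodosh–Mantoulidis–Schulze in dimensions 9 and 10, and to Chodosh–Mantoulidis–Schulze–Wang in dimension 11.

**(F7)** [CMSW, Theorem 1.2]. Let $(M',h)$ be closed and oriented, of dimension $n+1\le11$, and fix a nonzero class in $H_n(M';\mathbb Z)$. There are arbitrarily $C^\infty$-small perturbations of $h$ for which every minimizer in this class has smooth embedded support.

Let $S=\operatorname{sing}\Sigma$, which we may assume is nonempty. Put $m=|\Sigma|$ and $[\Sigma]=\partial[U_+]$. Let $N$ be as in Theorem 1(c). For every integral $(n+1)$-current $R$ compactly supported in $N$,
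$$\mathbf M_g([\Sigma]+\partial R)\ge m.\tag{9}$$
Indeed, $[U_+]+R$ is given by an integer-valued BV function $f$. By the coarea formula, the mass of its boundary is at least $P(\{f\ge1\})$, which is at least $m$ by (c).

We first make $\Sigma$ homologically minimizing in an auxiliary manifold, without changing the metric near $S$. Conformal constructions of this kind go back to Smale [Sm].

**Step 1. Adding a handle.** Since $S$ does not disconnect $M$, every component of $M\setminus\overline\Sigma$ borders $\Sigma$. As $\Sigma$ is connected, both $U_+$ and $U_-$ are connected.

After shrinking $N$, remove a small ball from each of $U_\pm\setminus\overline N$. Join the two boundary spheres by a tube, obtaining a closed oriented manifold $M'$. Extend $g$ from a neighbourhood of $\overline\Sigma\cup\overline N$ to $M'$. The set $M'\setminus\overline\Sigma$ is connected, so by the constancy theorem $[\Sigma]$ is not a boundary in $M'$.

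Fix a neighbourhood $N_1\Subset N$ of $S$. There is a neighbourhood $N_2\Subset N_1$ of $S$ such that
$$M'\setminus(N_1\cup\overline\Sigma)\ \text{ lies in one component of }\ M'\setminus(\overline{N_2}\cup\overline\Sigma).\tag{10}$$
To see this, cover $M'\setminus N_1$ by finitely many coordinate boxes whose closures avoid $S$, each cut by $\Sigma$ into at most two pieces. Join the pieces by finitely many arcs in $M'\setminus\overline\Sigma$. Choose $\overline{N_2}$ disjoint from the boxes and the arcs.

**Step 2. Making $\Sigma$ minimizing.** Choose a smooth compactly supported $\rho:\Sigma\to[0,1]$ with $\{\rho<1\}\Subset N_2$. Put $\eta=1-\rho^2$, so that $|d\eta|^2\le C(1-\eta)$.

Take an open set $\Omega\Subset\Sigma$ containing $\operatorname{spt}\rho$, and a thin tube $\mathcal T=\Omega\times(-\delta,\delta)$ in Fermi coordinates $(x,z)$. Choose a neighbourhood $N_0$ of $S$ with $\overline{N_0}\subset N_2\setminus\overline{\mathcal T}$. Choose a smooth $\psi\ge0$ on $M'$ whose zero set is $Z=\overline\Sigma\cup\overline{N_0}$ and which equals $z^2$ on $\mathcal T$. Set
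$$h_\Lambda=(1+\Lambda\psi)^{2/n}g.$$

On a small neighbourhood $\mathcal N$ of $Z$, define $\pi(x,z)=(x,\eta(x)z)$ in $\mathcal T$, and let $\pi$ be the identity elsewhere. If $\mathcal N$ is small enough, $\pi$ is smooth, is homotopic to the inclusion, and maps into $\Sigma\cup N_2$.

We estimate its Jacobian. In $\mathcal T$, write $g=g_z+dz^2$, and let $w(x,z)$ be the volume density of $g_z$. Minimality gives $w(x,z)=w(x,0)(1+O(z^2))$. On a hyperplane with unit conormal $\xi+c\,dz$, the $n$-dimensional Jacobian of $\pi$ with respect to $g$ is
$$J=\frac{w(x,\eta z)}{w(x,z)}\Big(c^2+|\eta\xi-cz\,d\eta|^2_{g_{\eta z}}\Big)^{1/2}.$$
Where $\eta=1$ we have $d\eta=0$ and $J=1$. Elsewhere, convexity of the squared norm gives
$$|\eta\xi-cz\,d\eta|_{g_{\eta z}}^2\le\eta|\xi|^2_{g_{\eta z}}+\frac{z^2|d\eta|_{g_{\eta z}}^2}{1-\eta}\le\eta\big(1+C(1-\eta)|z|\big)|\xi|^2_{g_z}+Cz^2.$$
For $\delta$ small, the right side is at most $|\xi|^2_{g_z}+Cz^2$. Hence $J\le1+Cz^2$. For large $\Lambda$, it follows that
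$$\mathbf M_g(\pi_\#T)\le\mathbf M_{h_\Lambda}(T)\tag{11}$$
for every integral $n$-cycle $T$ supported in $\mathcal N$.

Let $T_\Lambda$ minimize $h_\Lambda$-mass in the class of $[\Sigma]$. Its mass is at most $m$. In the metric $\Lambda^{-2/n}h_\Lambda$, it is stationary and has mass at most $m/\Lambda$. These rescaled metrics converge smoothly to $\psi^{2/n}g$ on $M'\setminus Z$. Monotonicity therefore forces $\operatorname{spt}T_\Lambda\subset\mathcal N$ for large $\Lambda$.

Write $\pi_\#T_\Lambda=[\Sigma]+\partial R$. By (10) and the constancy theorem, we may subtract a multiple of $[M']$ so that $\operatorname{spt}R\subset\overline{N_1}$. Then (9) and (11) give $\mathbf M_{h_\Lambda}(T_\Lambda)\ge m$.

Fix such a $\Lambda$ and put $h=h_\Lambda$. We have shown that $[\Sigma]$ is homologically minimizing in $(M',h)$, and that $h=g$ on $N_0$.

**Step 3. Smoothing.** Let $\psi'\ge0$ be smooth and vanish exactly on $\overline\Sigma$. For $\varepsilon>0$, every minimizer in the class of $[\Sigma]$ for the metric $(1+\varepsilon\psi')h$ has mass $m$ and is supported in $\overline\Sigma$. By the constancy theorem, its varifold is $\mathbf v(\Sigma)$.

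Apply (F7) to these metrics, use compactness of minimizers, and take a diagonal sequence. We obtain metrics $k_i\to h$ in $C^\infty$, and $k_i$-minimizers with smooth supports $\Sigma_i$ whose varifolds converge to $\mathbf v(\Sigma)$.

By monotonicity, $\Sigma_i\to\overline\Sigma$ in the Hausdorff sense, so we may regard $\Sigma_i$ as a hypersurface of $M$. By Allard's theorem, the convergence is smooth and of multiplicity one away from $S$. In particular $\mathbf v(\Sigma_i)\to\mathbf v(\Sigma)$.

Choose $\chi\in C_c^\infty(N_0;[0,1])$ equal to 1 near $S$. On $M$, put
$$\tilde g_i=\chi k_i+(1-\chi)g.$$
Then $\tilde g_i\to g$ smoothly. The mean curvature $H_i=\operatorname{div}_{\Sigma_i}\nu$ of $\Sigma_i$ for $\tilde g_i$ vanishes in a fixed neighbourhood of $S$. Elsewhere it tends to zero smoothly.

Near the support of $H_i$, the hypersurfaces $\Sigma_i$ have Fermi coordinates $(x,z)$ of uniform size. Let $f_i$ be $-zH_i(x)/n$ multiplied by a fixed cutoff in $z$, and extend it by zero. Then $f_i\to0$ in $C^\infty(M)$, and $H_i+n\,\partial_\nu f_i=0$ on $\Sigma_i$. So $\Sigma_i$ is minimal for $g_i=e^{2f_i}\tilde g_i$. This proves the first assertion.

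**Step 4. Positive Ricci curvature.** Suppose $\operatorname{Ric}_g>0$. On any minimal hypersurface, cutting off the constant function 1 around the singular set gives a test function with $Q<0$, because $\mathcal H^{n-2}(\operatorname{sing}\Sigma)=0$. So for $G=\mathbb Z$, types (II) and (III) cannot occur. By Theorem 1 and the first assertion, $g$ is a limit of metrics admitting a smooth closed embedded minimal hypersurface.

Multiply such a metric by $e^{2tf}$, where $f$ is smooth and equals the squared distance to the hypersurface near it. The hypersurface stays minimal, and its Jacobi spectrum shifts by $2nt$. It is therefore nondegenerate for small $t>0$; this device is from [IMN]. By the implicit function theorem, it persists for all nearby metrics. This gives the required open and dense set. ∎

## References

- [B] C. Bellettini, *Multiplicity-1 minmax minimal hypersurfaces in manifolds with positive Ricci curvature*, arXiv:2004.10112.
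- [BM] C. Bellettini, K. Marshall-Stevens, *On isolated singularities and generic regularity of min-max CMC hypersurfaces*, arXiv:2307.10388.
- [CC] E. Calabi, J. Cao, *Simple closed geodesics on convex surfaces*, J. Differential Geom. 36 (1992).
- [CL] G. Chambers, Y. Liokumovich, *Existence of minimal hypersurfaces in complete manifolds of finite volume*, Invent. Math. 219 (2020).
- [CLS] O. Chodosh, Y. Liokumovich, L. Spolaor, *Singular behavior and generic regularity of min-max minimal hypersurfaces*, Ars Inveniendi Analytica (2022), Paper 2.
- [CMSW] O. Chodosh, C. Mantoulidis, F. Schulze, Z. Wang, *Generic regularity for minimizing hypersurfaces in dimension 11*, arXiv:2506.12852.
- [F] H. Federer, *Geometric Measure Theory*, Springer, 1969.
- [FG] R. Finn, D. Gilbarg, *Asymptotic behavior and uniqueness of plane subsonic flows*, Comm. Pure Appl. Math. 10 (1957).
- [IMN] K. Irie, F. C. Marques, A. Neves, *Density of minimal hypersurfaces for generic metrics*, Ann. of Math. 187 (2018).
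- [KMN] D. Ketover, F. C. Marques, A. Neves, *The catenoid estimate and its geometric applications*, J. Differential Geom. 115 (2020).
- [LW] Y. Li, Z. Wang, *Generic regularity of minimal hypersurfaces in dimension 8*, arXiv:2012.05401.
- [MN] F. C. Marques, A. Neves, *Min-max theory and the Willmore conjecture*, Ann. of Math. 179 (2014).
- [MR] L. Mazet, H. Rosenberg, *Minimal hypersurfaces of least area*, J. Differential Geom. 106 (2017), 283–316.
- [P] J. Pitts, *Existence and Regularity of Minimal Surfaces on Riemannian Manifolds*, Princeton University Press, 1981.
- [RL] A. Ramírez-Luna, *Orientability of min-max hypersurfaces in manifolds of positive Ricci curvature*, preprint, 2019.
- [R] L. Rosales, *Generalizing Hopf's boundary point lemma*, Canad. Math. Bull. 62 (2019).
- [SS] R. Schoen, L. Simon, *Regularity of stable minimal hypersurfaces*, Comm. Pure Appl. Math. 34 (1981).
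- [Si] L. Simon, *Lectures on Geometric Measure Theory*, Australian National University, 1983.
- [Sm] N. Smale, *Singular homologically area minimizing surfaces of codimension one in Riemannian manifolds*, Invent. Math. 135 (1999).
- [So] A. Song, *Embeddedness of least area minimal hypersurfaces*, J. Differential Geom. 110 (2018).
- [V] E. Villa, *On the outer Minkowski content of sets*, Ann. Mat. Pura Appl. 188 (2009).
- [W1] B. White, *Currents and flat chains associated to varifolds, with an application to mean curvature flow*, Duke Math. J. 148 (2009).
- [W2] B. White, *The maximum principle for minimal varieties of arbitrary codimension*, Comm. Anal. Geom. 18 (2010).
- [Wi] N. Wickramasekera, *A general regularity theory for stable codimension 1 integral varifolds*, Ann. of Math. 179 (2014), 843–1007.
- [Z1] X. Zhou, *Min-max minimal hypersurface in $(M^{n+1},g)$ with $\operatorname{Ric}>0$ and $2\le n\le6$*, J. Differential Geom. 100 (2015).
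- [Z2] X. Zhou, *Min-max hypersurface in manifold of positive Ricci curvature*, J. Differential Geom. 105 (2017).
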